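\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Semialgebraic relations of unbounded sign-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the incidence matrices of points and intersections of two half-spaces in $\R^3$ have unbounded sign-rank. Thus bounded sign-rank is not preserved under intersection, which answers a question of Hatami, Hatami, Pires, Tao and Zhao. More generally, for all $d,D,m$ there is a matrix defined by $m+1$ bilinear inequalities of rank three that is not defined by any Boolean combination of $m$ polynomial inequalities of degree $D$ in dimension $d$.
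\end{abstract}

\section{Introduction}

The \emph{sign-rank} of a matrix $M$ with entries $\pm1$ is the smallest rank of a real matrix with sign pattern $M$. Equivalently, it is the least dimension in which $M$ is the incidence matrix of points and homogeneous half-spaces. Paturi and Simon \cite{PS} showed that its logarithm measures unbounded-error communication complexity, and proving lower bounds on it is a basic problem in complexity and learning theory.

Alon, Frankl and R\"odl \cite{AFR} showed by counting that some $N\times N$ matrices have sign-rank $\Omega(N)$. The first strong bound for an explicit matrix is due to Forster \cite{Forster}, and Razborov and Sherstov \cite{RS} extended his method considerably. These results concern matrices that are far from having any low-dimensional description. Much less is known about matrices that do come from geometry.

Such matrices are usually \emph{semialgebraic}. A matrix has description complexity $(d,D,m)$ if its rows and columns correspond to points of $\R^d$, and its entries are given by a Boolean combination of $m$ polynomial inequalities of degree at most $D$. A family of matrices has bounded sign-rank exactly when it has such a description with fixed $d$ and $D$ and with $m=1$. Can the number of inequalities always be reduced to one, at the price of increasing $d$ and $D$? This was asked by Hatami, Hatami, Pires, Tao and Zhao \cite{HHPTZ}, see also the survey \cite{HH}. An equivalent question is whether the sign-rank of the \emph{intersection}, or entrywise minimum, of two matrices is bounded by some function of their sign-ranks.

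The usual lower bound methods do not apply here. Alon, Pach, Pinchasi, Radoi\v ci\'c and Sharir \cite{APPRS} proved that matrices of constant description complexity contain constant submatrices of linear size, under any weighting of the rows and columns. It is shown in \cite{HHPTZ} that for such matrices neither the VC-dimension nor Forster's method gives more than a constant. There are also positive results: for intersections of two half-planes the sign-rank is bounded \cite{HHPTZ}.

For threshold degree, where the representing polynomial must use the given coordinates, the corresponding problem is well understood. Minsky and Papert \cite{MP} proved that the intersection of two half-spaces can have unbounded threshold degree, and Sherstov \cite{Sherstov} obtained polynomial bounds. For sign-rank, the closest result is that of Bun, Mande and Thaler \cite{BMT}, who found matrices of sign-rank at most $r$ whose intersection has sign-rank $r^{\Omega(\log r)}$. To our knowledge, this quasipolynomial gap was the largest known. Our main result shows that the gap is not bounded by any function.

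\begin{theorem}\label{thm:main}
For every $r$, there are finitely many points and finitely many intersections of two half-spaces in $\R^3$ whose incidence matrix has sign-rank greater than $r$. Moreover, this matrix is the intersection of two matrices of sign-rank at most $3$.
\end{theorem}

By the planar result above, the dimension cannot be lowered. The same proof shows that each further inequality adds expressive power that no choice of dimension and degree can replace.

\begin{theorem}\label{thm:hierarchy}
For all $d,D,m$, there are finitely many points and finitely many intersections of $m+1$ half-spaces in $\R^{m+2}$ whose incidence matrix is not semialgebraic of description complexity $(d,D,m)$.
\end{theorem}

Both statements follow from an exact characterization, proved in Subsection \ref{sect:final}. Our argument uses compactness and gives no explicit rate of growth. In particular, it does not decide whether the class of problems with polylogarithmic unbounded-error communication complexity is closed under intersection.

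Our attention to dominated terms draws on the work of Adibelli and Tomon \cite{AT} on Ramsey numbers of low-degree semialgebraic hypergraphs, which builds on that of Jin and Tomon \cite{JT}. They pass to a substructure by Ramsey's theorem and rewrite the defining function as a sum of exponentially separated terms, whose sign is then the sign of one dominant term. We consider domination in an unknown representation of minimum rank. A dominated term could be deleted, so minimality forbids domination, and this turns out to force the representation to be very regular. We use none of their lemmas directly.

\medskip

\noindent
\textbf{Organization.} Section \ref{sect:prelim} collects notation and auxiliary results, and Section \ref{sect:outline} sketches the argument. Section \ref{sect:warmup} treats smooth representations, where the obstruction is easy to see. The full proof is in Section \ref{sect:proof}.

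\section{Preliminaries}\label{sect:prelim}

A \emph{box} is a nonempty open axis-parallel box with rational corners. A set is \emph{somewhere dense} if it is dense in some box, \emph{meagre} if it is a countable union of nowhere dense sets, and \emph{comeagre} if its complement is meagre. A property holds for \emph{generic} points if it holds on a comeagre set. Besides the Baire category theorem, we use two facts from \cite[Section 8]{Kechris}. The first is the Kuratowski--Ulam theorem: a generic section of a meagre subset of $\R^i\times\R^j$ is meagre. The second is that a Borel map between Euclidean spaces has a continuous restriction to some comeagre set.

\subsection{Semialgebraic matrices}

\begin{definition}[Semialgebraic matrix]
A finite matrix $M$ with entries $\pm1$ is \textbf{semialgebraic of description complexity} $(d,D,m)$ if its rows and columns can be labelled by points of $\R^d$ so that the following holds. There are polynomials $F_1,\dots,F_m$ on $\R^d\times\R^d$ of degree at most $D$ such that the entry with labels $(x,y)$ is determined by which of the inequalities $F_i(x,y)\le 0$ hold.
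\end{definition}

Subtracting a small constant from $F_i$ makes all of its values on the labels nonzero. Expanding it in the monomials of $x$ then shows that
\begin{equation}\label{eq:linearize}
M=\Gamma(M_1,\dots,M_m),
\end{equation}
where $\Gamma:\{\pm1\}^m\to\{\pm1\}$ is applied entrywise and each $M_i$ has sign-rank at most $\binom{d+D}{d}$.

\subsection{Exponential separation}

A \emph{parity} is a function on $\{\pm1\}^n$ of the form $\eps\mapsto\pm\prod_{l\in I}\eps_l$, where $I$ may be empty.

\begin{lemma}\label{lem:separation}
Let $\pi_1,\dots,\pi_m$ be nonzero real polynomials in $n$ variables. There are $\lambda_1,\dots,\lambda_n>0$ and parities $\chi_1,\dots,\chi_m$ such that $\sgn\pi_i(\eps_1\lambda_1,\dots,\eps_n\lambda_n)=\chi_i(\eps)$ for all $i$ and all $\eps\in\{\pm1\}^n$.
\end{lemma}

\begin{proof}
Take an integer $N\ge2$ exceeding all the degrees, and let $\lambda_l=L^{N^l}$. Distinct monomials of $\pi_i$ become distinct powers of $L$, up to sign. For large $L$, one term of $\pi_i$ therefore outweighs all the others together. It is the same term for every $\eps$, and its sign is a parity.
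\end{proof}

The conjunction $\min(\eps_1,\dots,\eps_n)$ is not a function of $n-1$ parities. Indeed, a homomorphism $\{\pm1\}^n\to\{\pm1\}^{n-1}$ has a nontrivial kernel, so the parities fail to distinguish $(1,\dots,1)$ from some other vector. Together with Lemma \ref{lem:separation}, this is the classical argument by fans that an orthant of $\R^n$ cannot be described by fewer than $n$ inequalities, see \cite{ABR}.

\subsection{Points and lines}

Fix $n\ge1$, and let $X=\R\times\R^n$ and $Y=\R^n\times\R^n$. We call $x=(a,b)\in X$ a \emph{point}. We identify $y=(u,c)\in Y$ with the \emph{line} in $X$ parametrized by $y(a)=(a,au+c)$. Set
$$t(x,y)=b-au-c\in\R^n,\qquad Z=\{(x,y)\in X\times Y:t(x,y)=0\}.$$
Thus $Z$ is the set of incident pairs. Its projections to $X$ and $Y$ are open maps. Each coordinate $t_l=b_l-au_l-c_l$ has rank $3$ as a matrix indexed by $X\times Y$, and $\{x:t_l(x,y)>0\}$ is a half-space.

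Let $X_0=\Q^{n+1}$ and $Y_0=\Q^n\times(\Q+\sqrt2)^n$. No coordinate of $t$ vanishes on $X_0\times Y_0$. For $\phi:\{\pm1\}^n\to\{\pm1\}$, define the infinite matrix
$$M_\phi(x,y)=\phi(\sgn t_1(x,y),\dots,\sgn t_n(x,y)),\qquad (x,y)\in X_0\times Y_0.$$
Our examples are finite submatrices of $M_\phi$.

\begin{definition}[Window]
A \textbf{window} is a pair of open sets $U\subset X$ and $V\subset Y$ such that some point of $U$ lies on some line of $V$. It \textbf{contains} the window $(U',V')$ if $U'\subset U$ and $V'\subset V$.
\end{definition}

The next three lemmas are the properties of this geometry that we need.

\begin{lemma}\label{lem:diameter}
Every window contains a window whose incidence graph has diameter at most $8$.
\end{lemma}

\begin{proof}
Take an incident pair $((a_0,b_0),(u_0,c_0))$ of the window, and substitute
$$a=a_0+\delta a',\quad b=b_0+\delta a'u_0+\delta^2b',\quad u=u_0+\delta u',\quad c=c_0-\delta a_0u'+\delta^2c'.$$
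Then $t=\delta^2(b'-a'u'-c')$. Taking $\delta>0$ small, we see that it suffices to bound the diameter of the window $((-1,1)^{n+1},(-1,1)^{2n})$. There, the point $(a,b)$ lies on the line $(0,b)$, and the line $(u,c)$ contains the point $(0,c)$. Any two points $(0,c)$ and $(0,c')$ are joined to $(a,(c+c')/2)$ by lines of the window, provided that $a<1$ is close to $1$. The diameter is therefore at most $2+4+2$.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $N\subset X$ be meagre, and let $\cL$ be the set of lines $y$ such that $N\cap y$ is meagre in $y$. Then $\cL$ is comeagre in $Y$. Moreover, for every point $x\in X$, the lines of $\cL$ through $x$ are dense among all lines through $x$.
\end{lemma}

\begin{proof}
Apply the Kuratowski--Ulam theorem after a change of variables. For the first statement, use the homeomorphism $(u,c,a)\mapsto(u,a,au+c)$. For the second, write $x=(a_0,b_0)$ and use $(u,a)\mapsto(a,b_0+(a-a_0)u)$, which is a homeomorphism outside $a=a_0$.
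\end{proof}

For $s\ge0$, a continuous function $h$ on an open subset of $X$ or $Y$ is \emph{of class $\cH^s$} if
$$\int\|(\zeta h)(z,\cdot)\|_{H^s(\R^n)}^2\,dz<\infty$$
for every smooth $\zeta$ with compact support in its domain. Here $H^s$ is the $L^2$ Sobolev space, and $z$ stands for $a$ or $u$. This is a local property, and every continuous function is of class $\cH^0$.

If $\Theta$ is smooth with $\Theta(0)=0$, then bounded vector-valued functions satisfy $\|\Theta(h)\|_{H^s}\le C\|h\|_{H^s}$, where $C$ depends on $h$ only through $\|h\|_\infty$ \cite[Lemma A.9]{Tao}. Applying this for each $z$ after localizing, we see that a smooth function of finitely many functions of class $\cH^s$ is of class $\cH^s$. The following is a form of the standard smoothing estimate for the X-ray transform.

\begin{lemma}\label{lem:smoothing}
The operators
$$Th(u,c)=\int h(a,au+c)\,da,\qquad T^*h(a,b)=\int h(u,b-au)\,du$$
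map compactly supported functions of class $\cH^s$ to functions of class $\cH^{s+1/2}$.
\end{lemma}

\begin{proof}
Continuity is clear. After taking the Fourier transform in the last $n$ variables, $T$ acts at frequency $\xi$ by the kernel $e^{ia\ip{u}{\xi}}$, and $T^*$ acts by the adjoint. For fixed $L$, consider this kernel as an operator from $L^2(\{|a|\le L\})$ to $L^2(\{|u|\le L\})$. Its squared norm is $O(1)$ trivially. It is also $O(1/|\xi|)$, by Plancherel's theorem in the component of $u$ parallel to $\xi$. Multiplying by $(1+|\xi|)^{2s+1}$ and integrating over $\xi$ gives the result.
\end{proof}

\subsection{Ordered fields}

By Tarski's theorem, a finite system of polynomial inequalities with integer coefficients that is solvable in some real closed field is solvable in $\R$. The residue field of a convex subring of a real closed field is again real closed \cite{CD}.

We write $\K$ for an ultrapower of $\R$ along a nonprincipal ultrafilter on $\mathbb N$, see \cite{Goldblatt}. It is a real closed field containing $\R$. A set is \emph{internal} if it is an ultraproduct of ordinary sets. A nonempty bounded internal subset of $\K$ has a supremum, and an internal function on an ultraproduct of nonempty finite sets attains its maximum. We often use \emph{saturation}: countably many internal sets with the finite intersection property have a common element.

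Give a real closed field $\F$ its order topology. We identify a subspace of $\F^r$ with the matrix of the orthogonal projection onto it. This defines convergence of subspaces, and continuity and smoothness of families of subspaces.

\begin{lemma}\label{lem:subspaces}
\textup{(a)} Suppose that $E_{i,\nu}\to E_i$ as $\nu\to\infty$, for $i=1,\dots,l$. Then $\dim\sum_iE_{i,\nu}\ge\dim\sum_iE_i$ for large $\nu$. If equality holds for large $\nu$, then $\sum_iE_{i,\nu}\to\sum_iE_i$. Over $\R$, a finite sum of $C^k$ families that has constant dimension is $C^k$.

\textup{(b)} Let $v_1,\dots,v_l$ be $C^1$ maps from a box to $\R^r$. If their span has constant dimension and contains their first partial derivatives at every point, then it is constant.
\end{lemma}

\begin{proof}
For (a), choose a basis of $\sum_iE_i$ from $\bigcup_iE_i$, and project each basis vector to the corresponding $E_{i,\nu}$. The resulting matrices $M_\nu$ converge to a matrix with independent columns. Hence they eventually have independent columns, and the projections $M_\nu(M_\nu^TM_\nu)^{-1}M_\nu^T$ converge. The same formula gives smoothness.

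For (b), let $P$ be the projection onto the span. Differentiating $Pv_i=v_i$ gives $(\partial P)P=0$. By symmetry $P\,\partial P=0$, so $\partial P=\partial(P^2)=0$.
\end{proof}

\subsection{Ramsey theory}

In place of Ramsey's theorem, we use the theorem of Halpern and L\"auchli \cite[Theorem 1]{HL}. The following statement is that theorem for the trees of dyadic subboxes of $U$ and $V$, with each subbox represented by one of its points in $X_0$ or $Y_0$.

\begin{theorem}\label{thm:HL}
Color $X_0\times Y_0$ with two colors, and let $U\subset X$ and $V\subset Y$ be boxes. There are boxes $U'\subset U$ and $V'\subset V$ and a color with the following property. For every $\delta>0$, there is a set $X'\times Y'\subset X_0\times Y_0$ of this color such that each point of $U'$ is within $\delta$ of $X'$, and each point of $V'$ is within $\delta$ of $Y'$.
\end{theorem}

\section{Proof outline}\label{sect:outline}

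Take $n=2$, and suppose that on every finite set the condition $t_1,t_2>0$ is represented by the sign of $\ip{f(x)}{g(y)}$, with $f(x),g(y)\in\R^r$. We would like to pass to a limit and take the first nonzero term of the Taylor expansion of $\ip{f}{g}$ in $t$ at an incident pair. This would be a polynomial that is positive on one quadrant and negative on the other three, apart from its zeros, which Lemma \ref{lem:separation} forbids.

There are two difficulties. The first is that the limit may degenerate, because the terms of $\ip{f}{g}$ can have wildly different sizes. Here we take $r$ to be minimal. Suppose that the vectors $g(y)$ are well spread on every small box, while the vectors $f(x)$ on some box are close to a hyperplane. Then the term orthogonal to the hyperplane is dominated and can be deleted, which lowers the rank. Hence being well spread passes from lines to the points on them and back, and by Lemma \ref{lem:diameter} it reaches the whole window. This lets us choose one basis and one scale for the entire representation. We obtain a nondegenerate limit over some ordered field $\F$.

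The second difficulty is that the limit need not be continuous, let alone smooth. We study instead the span $W(y)$ of the vectors $f(x)$ along the line $y$. Lemma \ref{lem:pencil} implies that $W$ extends continuously to a box. If $\F\neq\R$, then $\F$ is totally disconnected, so $W$ is constant, and this contradicts nondegeneracy. If $\F=\R$, then Lemma \ref{lem:smoothing} makes $W$ as smooth as we need. The Taylor expansion of $W$ then supplies the forbidden polynomial.

For $m$ inequalities, we first use Theorem \ref{thm:HL} to make each of them locally constant on a dense open set. The argument above then gives one polynomial for each inequality, and Lemma \ref{lem:separation} turns these polynomials into $m$ parities.

\section{Warm-up: smooth representations}\label{sect:warmup}

We first show why the conjunction of two inequalities has no smooth representation.

\begin{lemma}
Let $n=2$. There are no smooth maps $f:X\to\R^r$ and $g:Y\to\R^r$ such that $\ip{f(x)}{g(y)}$ has the sign of $\min(t_1,t_2)$ whenever $t_1t_2\neq0$.
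\end{lemma}

\begin{proof}
Restrict to $a=0$ and $u=0$, so that $f=f(b)$, $g=g(c)$ and $t=b-c$. Let $W_i(b)$ be the span of the partial derivatives of $f$ of order at most $i$. Choose a box on which $W_0,\dots,W_{r+1}$ have constant dimensions. Then $W_i=W_{i+1}$ for some $i$, and $W_i$ is constant on the box by Lemma \ref{lem:subspaces}(b).

Fix $c$ in the box. The function $b\mapsto\ip{f(b)}{g(c)}$ does not vanish identically there, so $g(c)$ is not orthogonal to $W_i$. Thus the Taylor series of this function at $b=c$ has a first nonzero homogeneous part $\pi(t)$. It satisfies $\sgn\pi(t)=\sgn\min(t_1,t_2)$ whenever $t_1t_2\pi(t)\neq0$. By Lemma \ref{lem:separation}, the conjunction of two signs is a parity, a contradiction.
\end{proof}

This proof did not use the term $au$, but the general proof must. On any finite set with $a=0$, $u=0$ and $t_1t_2\ne0$, the rank three function
$$1-L^{c_1-b_1}-L^{c_2-b_2}$$
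has the sign of $\min(t_1,t_2)$ once $L$ is large. Exponentially separated terms can therefore compute a conjunction. The next section shows that they cannot do so when $a$ and $u$ vary.

\section{Relations of bounded sign-rank}\label{sect:proof}

We begin by passing from finite matrices to relations on $X\times Y$. The second and third subsections deal with the two difficulties described in the outline, starting with regularity. The fourth extracts the polynomial, and the fifth completes the proof.

\subsection{Patterns}

\begin{definition}[Pattern]
A \textbf{pattern} is a locally constant function $R:\Omega\to\{\pm1\}$ on a dense open set $\Omega\subset X\times Y$. Its \textbf{rank} on a window $(U,V)$ is the least $r$ such that for all finite $X'\subset U$ and $Y'\subset V$, there are $f:X'\to\R^r$ and $g:Y'\to\R^r$ with
$$R(x,y)\ip{f(x)}{g(y)}>0\qquad\text{for all }(x,y)\in\Omega\cap(X'\times Y').$$
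The pattern has \textbf{finite rank} if its rank on $(X,Y)$ is finite.
\end{definition}

By Tarski's theorem, the rank does not change if we allow vectors over any real closed field.

\begin{lemma}\label{lem:patterns}
Fix $\phi$, $\Gamma$ and $r$. Suppose that every finite submatrix of $M_\phi$ equals $\Gamma(M_1,\dots,M_m)$ for some matrices $M_i$ of sign-rank at most $r$. Then there are patterns $R_1,\dots,R_m$ of finite rank with a common domain $\Omega$, on which $t_1\cdots t_n\neq0$ and $\Gamma(R_1,\dots,R_m)=\phi(\sgn t)$.
\end{lemma}

\begin{proof}
Consider the tuples $(R_1,\dots,R_m)$ of functions $X_0\times Y_0\to\{\pm1\}$ such that $\Gamma(R_1,\dots,R_m)=M_\phi$ and all finite submatrices of each $R_i$ have sign-rank at most $r$. They form a compact set $\mathcal C$ in the product topology, which is nonempty by compactness.

Enumerate the triples $(U,V,i)$, where $U\subset X$ and $V\subset Y$ are boxes and $1\le i\le m$. For each triple in turn, we impose a constraint that $R_i$ takes a prescribed value on all pairs in $U'\times V'$, for some boxes $U'\subset U$ and $V'\subset V$. We claim that the constraints can be kept satisfiable in $\mathcal C$.

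Take a tuple satisfying the earlier constraints, and let $U',V'$ and the value be given by Theorem \ref{thm:HL} applied to $R_i$. For every $\nu$, there are maps $\alpha_\nu:X_0\to X_0$ and $\beta_\nu:Y_0\to Y_0$ that move each element by at most $1/\nu$, such that $R_i(\alpha_\nu(x),\beta_\nu(y))$ has this value whenever $x\in U'$ and $y\in V'$. Compose the whole tuple with $(\alpha_\nu,\beta_\nu)$ and take a subsequential limit. The limit satisfies the new constraint and the bound on sign-rank. It satisfies the earlier constraints because boxes are open. It lies in $\mathcal C$ because $M_\phi$ is locally constant.

By compactness, some tuple in $\mathcal C$ satisfies all the constraints. Each of its members $R_i$ extends to a pattern on the union of the corresponding sets $U'\times V'$. This pattern has rank at most $r$, as finite sets can be perturbed into $X_0$ and $Y_0$. Let $\Omega$ be the intersection of the $m$ domains with $\{t_1\cdots t_n\neq0\}$.
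\end{proof}

\subsection{Spans along lines}

The next lemma passes from generic continuity to continuity, and then to smoothness. This scheme is familiar from the regularity theory of functional equations \cite{Jarai}.

\begin{lemma}\label{lem:regularity}
Let $\F$ be a real closed field, let $(U,V)$ be a window, and let $E$ be a continuous family of nonzero subspaces of $\F^r$ on a comeagre subset $G$ of $U$. Then $(U,V)$ contains a window $(U',V')$, with $V'$ a box, such that there is a continuous family $W$ on all of $V'$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] $E(x)\subset W(y)$ whenever $x\in G\cap U'$ lies on $y\in V'$.
\item[\textup{(ii)}] $W(y)=\sum_{x\in y\cap G\cap U'}E(x)$ for generic $y\in V'$.
\end{enumerate}
If $\F=\R$, then $W$ can be chosen to be of class $C^r$.
\end{lemma}

\begin{proof}
Let $\cL$ be given by Lemma \ref{lem:pencil} for $N=U\setminus G$. For a window $(U_1,V_1)$ contained in $(U,V)$, set
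$$w(U_1,V_1)=\max_{y\in\cL\cap V_1}\ \dim\sum_{x\in y\cap G\cap U_1}E(x).$$
This is positive and does not increase when the window shrinks. Replacing $(U,V)$ by a window that minimizes it, we may assume that it has the same value $w$ on all windows contained in $(U,V)$. For $y\in\cL\cap V$, define
$$W(y)=\sum_{x\in y\cap G\cap U}E(x).$$
If $y_\nu\to y$ in $\cL\cap V$, then every point of $y\cap G\cap U$ is a limit of points of $y_\nu\cap G\cap U$. Shrink $V$ to a small box around a line with $\dim W(y)=w$. By Lemma \ref{lem:subspaces}(a), $W$ now has dimension $w$ and is continuous on $\cL\cap V$.

\step{CONTINUITY} An \emph{envelope} on a window $(U_1,V_1)$ contained in $(U,V)$ is a continuous family $A$ of subspaces, defined on all of $U_1$, with two properties. First, $E(x)\subset A(x)$ for $x\in G\cap U_1$. Second, $A(x)\subset W(y)$ whenever $x\in U_1$ lies on $y\in\cL\cap V_1$. Define
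$$A_{V_1}(x)=\bigcap\{W(y):y\in\cL\cap V_1,\ x\in y\}.$$

\begin{claim}\label{cl:envelope}
For every window $(U_1,V_1)$ contained in $(U,V)$, there is a box $U_2\subset U_1$ such that $(U_2,V_1)$ is a window and $A_{V_1}$ is an envelope on it.
\end{claim}

\begin{proof}
The points of $U_1$ that lie on a line of $V_1$ form a nonempty open set. Choose a point of this set at which $\dim A_{V_1}$ is smallest. If $x_\nu\to x$, then by Lemma \ref{lem:pencil} every line of $\cL\cap V_1$ through $x$ is a limit of lines of $\cL\cap V_1$ through $x_\nu$. Lemma \ref{lem:subspaces}(a), applied to orthogonal complements, shows that $A_{V_1}$ has constant dimension and is continuous near the chosen point. The two inclusions hold by definition.
\end{proof}

\begin{claim}\label{cl:extend}
If $A$ is an envelope on $(U_1,V_1)$, then there are a box $V_2\subset V_1$ and numbers $a_1,\dots,a_l$ such that $y\mapsto\sum_iA(y(a_i))$ is defined and continuous on $V_2$, and equals $W$ on $\cL\cap V_2$.
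\end{claim}

\begin{proof}
Since $w(U_1,V_1)=w$, there are $y_1\in\cL\cap V_1$ and points $y_1(a_i)\in G\cap U_1$ with $\dim\sum_iE(y_1(a_i))=w$. For $y$ in a small box $V_2$ around $y_1$, the space $\sum_iA(y(a_i))$ has dimension at least $w$. If $y\in\cL$, it is contained in $W(y)$, and so equals $W(y)$. As $\cL$ is dense, Lemma \ref{lem:subspaces}(a) shows that it has dimension exactly $w$ throughout $V_2$, and hence is continuous.
\end{proof}

By the two claims, we may shrink $V$ so that $W$ extends continuously to $V$. With $U'=U$, property (ii) holds by definition. Property (i) holds for lines of $\cL$, and then for all lines by Lemma \ref{lem:pencil} and continuity. Both properties survive any further shrinking of $V$. By continuity, we may also define envelopes and $A_{V_1}$ using all lines of $V_1$ through $x$, or any dense set of them.

\step{SMOOTHNESS} Let $\F=\R$, and write $P_A$ and $P_W$ for the projection matrices. Consider a family of positive semidefinite matrices that has constant rank $k$ and is of class $\cH^s$. Its range and kernel are also of class $\cH^s$. Indeed, near a positive semidefinite matrix of rank $k$, the spectral projection belonging to the $k$ largest eigenvalues is a smooth function of a symmetric matrix.

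Suppose that $A$ is an envelope of class $\cH^s$ on a window $(U_1,V_1)$. Such an envelope exists for $s=0$. Take $y_1$ and $a_i$ as in the proof of Claim \ref{cl:extend}. Let $\zeta\ge0$ be smooth, compactly supported in $U_1$, and positive at the points $y_1(a_i)$. The range of an integral of a continuous family of positive semidefinite matrices is the sum of their ranges. Hence $T(\zeta P_A)(y)$ has range $W(y)$ for $y$ in a box $V_2$ around $y_1$. By Lemma \ref{lem:smoothing}, $W$ is of class $\cH^{s+1/2}$ on $V_2$.

Next, let $\zeta'\ge0$ be smooth, compactly supported in $V_2$, and positive exactly on a box $V_3$ around $y_1$. The kernel of $T^*(\zeta'(I-P_W))(x)$ is $A_{V_3}(x)$. By Claim \ref{cl:envelope} and Lemma \ref{lem:smoothing}, this is an envelope of class $\cH^{s+1}$ on a smaller window.

After finitely many rounds, $W$ is of class $\cH^s$ on a box $V_4$, with $s>r+n/2$. By the Sobolev embedding theorem, $W(u,\cdot)$ is of class $C^r$ for almost every $u$, and so for a dense set of $u$. By Claim \ref{cl:envelope}, $A_{V_4}$ is an envelope on some window $(U_4,V_4)$ with $U_4$ a box. At a fixed point $(a,b)\in U_4$, we have
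$$A_{V_4}(a,b)=\bigcap_{i=1}^lW(u_i,b-au_i)$$
for finitely many $u_i$ from this dense set. Near that point, the left side has constant dimension and is contained in the right side, whose dimension cannot increase. So the identity persists nearby, and we obtain an envelope of class $C^r$. Claim \ref{cl:extend} now shows that $W$ is of class $C^r$ on some box $V'$.
\end{proof}

\subsection{Removing dominated terms}

The following is our main technical lemma. It produces a real limit of the finite representations that does not degenerate anywhere on a window.

\begin{lemma}\label{lem:real}
Let $R:\Omega\to\{\pm1\}$ be a pattern of finite rank. Every window contains a window $(U,V)$ for which there are $r\ge1$ and Borel maps $f:U\to\R^r$ and $g:V\to\R^r$, whose values are unit vectors, such that
\begin{enumerate}
\item[\textup{(i)}] $R(x,y)\ip{f(x)}{g(y)}\ge0$ for all $(x,y)\in\Omega\cap(U\times V)$;
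\item[\textup{(ii)}] the values of $f$ on any somewhere dense subset of $U$ span $\R^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inside the given window, choose one on which the rank $r$ of $R$ is smallest. Inside that, choose a window $(U,V)$ as in Lemma \ref{lem:diameter}. Then $R$ has rank exactly $r$ on every window contained in $(U,V)$. In this proof, all boxes are contained in $U$ or in $V$.

Take increasing sequences of finite sets $X_\nu\subset U$ and $Y_\nu\subset V$, for $\nu\ge1$, with dense unions. Represent $R$ on them by nonzero vectors $f_\nu(x),g_\nu(y)\in\R^r$. For a box $B$, let $S(B)\subset\K^r$ be the ultraproduct of the sets $f_\nu(X_\nu\cap B)$ or $g_\nu(Y_\nu\cap B)$, as appropriate. For $z$ in $U$ or $V$, let $S(z)=\bigcap_{B\ni z}S(B)$. These sets have two basic properties.
\begin{enumerate}
\item[(S1)] If $B\times B'\subset\Omega$, then $\ip pq$ has the sign that $R$ takes on $B\times B'$, for all $p\in S(B)$ and $q\in S(B')$.
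\item[(S2)] If an internal set of $j$-tuples meets $S(B)^j$ for every box $B\ni z$, then it meets $S(z)^j$.
\end{enumerate}
Property (S2) is an instance of saturation. It shows that $S(z)\neq\emptyset$, and that the set of $z$ for which $S(z)^j$ meets a given internal set is relatively closed.

A \emph{change of basis} applies some $M\in\mathrm{GL}_r(\K)$ to the vectors attached to points, and $M^{-T}$ to those attached to lines. It preserves (S1) and (S2). In a given basis, define the \emph{width} of a box by
$$\wid(B)=\min_{|e|=1}\ \max_{p\in S(B)}\frac{|\ip ep|}{|p|}\le1.$$
Widths are positive. Indeed, if $S(B)$ lay in a hyperplane, then $R$ would have rank less than $r$ on the window $(B,V)$ or $(U,B)$. By Hadamard's inequality,
\begin{equation}\label{eq:hadamard}
|\det(p_1,\dots,p_r)|\le r^{r/2}\wid(B)\,|p_1|\cdots|p_r|\qquad\text{for }p_1,\dots,p_r\in S(B).
\end{equation}

\step{DELETING A DOMINATED TERM} For a unit vector $e$ and $\eta\in\K$, let $N(e,\eta)$ be the set of $z$ such that $|\ip ep|\le\eta|p|$ for some $p\in S(z)$. This set is relatively closed. Put $\gamma=(2r)^{-8}$.

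\begin{claim}\label{cl:spread}
Suppose that all boxes inside some nonempty open subset $O$ of $U$ or $V$ have width at least $\rho>0$. Then every box has width at least $\gamma\rho$, and every set $N(e,\gamma\rho)$ is nowhere dense.
\end{claim}

\begin{proof}
Let $O'$ be the open set of neighbors of $O$ in the incidence graph of $(U,V)$. We show that no box $B\subset O'$ is contained in $N(e,\rho/(2r))$. This implies that all boxes inside $O'$ have width at least $\rho/(2r)$. Since the graph has diameter at most $8$, the claim then follows by repeating the step eight times.

The step is symmetric in points and lines, so let $O\subset V$. Suppose that such a box $B$ exists, and take finite sets $X'\subset B$ and $Y'\subset O$. For $x\in X'$, choose a normalized vector $p_x$ from $S(x)$ with $|\ip e{p_x}|\le\rho/(2r)$. For $y\in Y'$, choose a box $B_y\subset O$ around $y$ so small that (S1) applies to $S(x)$ and $S(B_y)$ whenever $x\in X'$ and $(x,y)\in\Omega$.

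Let $q_1,\dots,q_r$ be normalized vectors from $S(B_y)$ that maximize $|\det(q_1,\dots,q_r)|$, and let $q_y$ be their sum. By Cramer's rule, every normalized vector from $S(B_y)$ is a combination of the $q_i$ with coefficients in $[-1,1]$. So for $(x,y)\in\Omega$,
$$R(x,y)\ip{p_x}{q_y}=\sum_{i=1}^r|\ip{p_x}{q_i}|\ge\wid(B_y)\ge\rho.$$
On the other hand, $|\ip e{p_x}\ip e{q_y}|\le\rho/2$. Projecting all the vectors $p_x$ and $q_y$ onto $e^\perp$ therefore preserves the signs. Thus $R$ has rank less than $r$ on the window $(B,O)$, a contradiction.
\end{proof}

We also need a way to choose a basis. Let $B\subset U$ be a box and let $h$ be a positive internal function on $S(B)$. For a box $B'\subset B$, let $\vol_h(B')$ be the largest absolute value of the determinant of $r$ vectors $p/h(p)$ with $p\in S(B')$. Use as a basis $r$ such vectors attaining $\vol_h(B)$. In this basis, every $p/h(p)$ with $p\in S(B)$ has length at most $\sqrt r$. Hence \eqref{eq:hadamard} gives
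\begin{equation}\label{eq:volume}
\wid(B')\ge r^{-r}\,\frac{\vol_h(B')}{\vol_h(B)}\qquad\text{for all boxes }B'\subset B.
\end{equation}
For a fixed function $h$, the ratio on the right does not depend on the basis.

\step{CHOOSING THE SCALE} Call $\rho>0$ \emph{attainable} if in some basis all boxes have width at least $\rho$. Enumerate the boxes, and let $\rho_i\in(0,1]$ be the supremum, over all bases, of the smallest width among the first $i$ boxes. Put $\theta_i=\rho_i/i$. Call $\eta\in\K$ \emph{negligible} if $|\eta|<\theta_i$ for every $i$.

\begin{claim}\label{cl:negligible}
\textup{(a)} A positive negligible number is infinitesimal and attainable.

\textup{(b)} An infinitesimal multiple of an attainable number is negligible.

\textup{(c)} Any countable set of negligible numbers has a positive negligible strict upper bound.

\textup{(d)} The square root of a positive negligible number is negligible.
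\end{claim}

\begin{proof}
Parts (a) and (c) follow from saturation. Part (b) holds because an attainable number is at most $\rho_i$ for all $i$.

For (d), let $\rho>0$ be negligible. Take a basis in which all widths are at least $\rho$, and let $h(p)=|p|$. Choosing vectors greedily shows that $\rho^r\le\vol_h(B)\le1$ for all boxes $B\subset U$. Along a decreasing chain of boxes, the volume can drop by a factor $\rho^{1/4}$ at most $4r$ times. So some box $B$ satisfies $\vol_h(B')\ge\rho^{1/4}\vol_h(B)$ for all $B'\subset B$. By \eqref{eq:volume} and Claim \ref{cl:spread}, the number $\gamma r^{-r}\rho^{1/4}$ is attainable. Now (b) applies to $\sqrt\rho$.
\end{proof}

By (d), the numbers that are zero or have a non-negligible inverse form a convex subring of $\K$ containing $\R$. Its maximal ideal consists of the negligible numbers. Let $\F\supset\R$ be the residue field. The residues of the $\theta_i$ are positive and tend to zero in $\F$.

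\begin{claim}\label{cl:basis}
There is a basis in which $N(e,\eta)$ is nowhere dense for every unit vector $e$ and every negligible $\eta>0$.
\end{claim}

\begin{proof}
Fix a nonzero linear form on the vectors attached to points, and let $h$ be its absolute value. We only consider boxes $B\subset U$ such that $h>0$ on $S(B)$.

Let $\rho>0$ be negligible, and take a basis in which all widths are at least $\rho$. In this basis $h(p)=\lambda|\ip ep|$ for some $\lambda>0$ and some unit vector $e$. By Claim \ref{cl:spread} and (S2), there is a box $B$ with $\gamma\rho|p|\le h(p)/\lambda\le|p|$ for all $p\in S(B)$. Comparing $h$ with the norm, we get
\begin{equation}\label{eq:ratio}
\frac{\vol_h(B')}{\vol_h(B)}\ge\rho^r(\gamma\rho)^r\ge\rho^{3r}\qquad\text{for all boxes }B'\subset B.
\end{equation}

Suppose that every box under consideration had a subbox with a negligible volume ratio. There are countably many boxes, so by Claim \ref{cl:negligible}(c) and (d) all these ratios would be smaller than $\rho^{3r}$ for a single negligible $\rho>0$. This contradicts \eqref{eq:ratio}. Hence there is a box $B$ for which no ratio is negligible. By \eqref{eq:volume}, there is a basis in which no box inside $B$ has negligible width. Apply Claim \ref{cl:spread} in this basis with $\rho=\eta/\gamma$.
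\end{proof}

Fix this basis. Let $\bar S(z)\subset\F^r$ be the set of residues of the unit vectors $p/|p|$ with $p\in S(z)$. Then the following hold.
\begin{enumerate}
\item[(S3)] $R(x,y)\ip pq\ge0$ for all $(x,y)\in\Omega\cap(U\times V)$, $p\in\bar S(x)$ and $q\in\bar S(y)$.
\item[(S4)] If one vector is chosen from $\bar S(x)$ for each $x$ in a somewhere dense subset of $U$, then the chosen vectors span $\F^r$.
\end{enumerate}
Property (S3) follows from (S1). If (S4) failed, it would fail for a countable somewhere dense set. By Claim \ref{cl:negligible}(c), this set would lie in some $N(e,\eta)$ with $\eta$ negligible, contrary to Claim \ref{cl:basis}.

\step{THE RESIDUE FIELD IS $\R$} Suppose that $\F\neq\R$. Then some infinitesimal $\eta_0>0$ is not negligible. Moreover, $\F$ is totally disconnected. Indeed, for $\alpha\neq\beta$, the elements $\xi$ with $(\xi-\alpha)/(\beta-\alpha)$ infinitesimal form an open and closed set that contains $\alpha$ but not $\beta$.

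Let $E(z)$ be the span of $\bar S(z)$, and let $P(z)$ be the projection onto it. Let $D_{j,i}$ be the relatively closed set of $z$ such that some $j$ normalized vectors from $S(z)$ have Gram determinant at least $\theta_i$. Then $\dim E(z)\ge j$ if and only if $z\in\bigcup_iD_{j,i}$. Take the largest $j$ for which this union is not meagre in $U$. Some $D_{j,i}$ contains a box $U_1\subset U$, and $G=\{x\in U_1:\dim E(x)=j\}$ is comeagre in $U_1$.

We have $j<r$. Otherwise, \eqref{eq:hadamard} and Claim \ref{cl:spread} would make $\gamma r^{-r}\theta_i$ attainable. Then $\eta_0\gamma r^{-r}\theta_i$ would be negligible, although each of its factors has a nonzero residue.

For every $x'\in U_1$, choose an $r\times j$ matrix $M(x')$ with columns in $\bar S(x')$ and Gram determinant at least the residue of $\theta_i$. The matrices $(M^TM)^{-1}$ are uniformly bounded in $\F$. Let $\Pi=M(M^TM)^{-1}M^T$. We claim that for $x\in G$,
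\begin{equation}\label{eq:limit}
M(x')-P(x)M(x')\to0\quad\text{and}\quad\Pi(x')\to P(x)\qquad\text{as }x'\to x.
\end{equation}
To see this, lift $P(x)$ to a matrix $\tilde P$ over $\K$. For each $l$, the internal set $\{p:|p-\tilde Pp|\ge\theta_l|p|\}$ misses $S(x)$. By (S2), it misses $S(B)$ for some box $B\ni x$. This proves the first limit, which gives $\Pi(x')-P(x)\Pi(x')\to0$. The second limit follows because orthogonal projections of equal rank satisfy $\tr((\Pi-P)^2)=2\tr(\Pi-P\Pi)$. In particular, $E$ is continuous on $G$.

Repeat this construction inside the open set of lines of $V$ that meet $U_1$. We get a box $V_1$, a comeagre set $G'\subset V_1$, and matrices $M(y')$ and $\Pi(y')$ satisfying the analogue of \eqref{eq:limit} at every $y\in G'$.

\begin{claim}\label{cl:orthogonal}
If $x\in G$ lies on $y\in G'$, then $E(x)$ is orthogonal to $E(y)$.
\end{claim}

\begin{proof}
Suppose that $P(x)P(y)\neq0$. By \eqref{eq:limit}, the matrix $\Pi(x')\Pi(y')$ is bounded away from zero for $(x',y')$ near $(x,y)$. Hence so is $M(x')^TM(y')$. Let $p(x')$ and $q(y')$ be the sums of the columns of $M(x')$ and $M(y')$. By (S3), there is no cancellation among the entries of $M(x')^TM(y')$ when $(x',y')\in\Omega$. So there is $\kappa>0$ in $\F$ with
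$$R(x',y')\ip{p(x')}{q(y')}\ge\kappa$$
for all $(x',y')\in\Omega$ near $(x,y)$. By \eqref{eq:limit}, the contribution of $p(x')-P(x)p(x')$ tends to zero, so it can be deleted without changing the sign. Thus $R$ has rank at most $j<r$ on a window around $(x,y)$, a contradiction.
\end{proof}

Apply Lemma \ref{lem:regularity} to $E$ and the window $(U_1,V_1)$. The resulting family $W$ is continuous on a box, and $\F$ is totally disconnected, so $W$ is constant. By Lemma \ref{lem:regularity}(ii) and Claim \ref{cl:orthogonal}, it is a proper subspace of $\F^r$. By Lemma \ref{lem:regularity}(i), it contains $\bar S(x)$ for a somewhere dense set of points $x$. This contradicts (S4).

We conclude that $\F=\R$. By saturation, the set of pairs $(z,p)$ with $p\in\bar S(z)$ is then relatively closed. In particular, each $\bar S(z)$ is compact. Let $f(x)$ and $g(y)$ be the lexicographically smallest elements of $\bar S(x)$ and $\bar S(y)$. These maps are Borel, and (S3) and (S4) give (i) and (ii).
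\end{proof}

\subsection{Tangent polynomials}

For an incident pair $(x,y)$ with $y=(u,c)$, write $y_\tau=(u,c-\tau)$. Then $t(x,y_\tau)=\tau$.

\begin{definition}[Tangent polynomial]
A nonzero homogeneous polynomial $\pi$ on $\R^n$ of degree $j\ge0$ is \textbf{tangent} to the pattern $R:\Omega\to\{\pm1\}$ at $(x,y)\in Z$ if
$$R(x,y_\tau)\,\pi(\tau)\ge-o(|\tau|^j)$$
as $\tau\to0$ through nonzero values with $(x,y_\tau)\in\Omega$.
\end{definition}

\begin{lemma}\label{lem:tangent}
A pattern of finite rank has a tangent polynomial at a generic point of $Z$.
\end{lemma}

\begin{proof}
It suffices to find, among the incident pairs of any given window, a nonempty open subset of $Z$ whose generic points have tangent polynomials. Apply Lemma \ref{lem:real} in the window, and let $G$ be a comeagre set on which $f$ is continuous. Then apply Lemma \ref{lem:regularity} with $E(x)=\R f(x)$. We obtain a window $(U',V')$ and a $C^r$ family $W$ on $V'$. Let $P(y)$ be the projection onto $W(y)$. Let $G'$ be a comeagre subset of $V'$ on which $g$ is continuous and Lemma \ref{lem:regularity}(ii) holds. Below, $\partial^\mu$ denotes a partial derivative in the variables $c$.

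We first show that $\partial^\mu P(y)g(y)\neq0$ for some $y\in G'$ and $|\mu|\le r$. Suppose not, and let $W_i(y)$ be the span of the columns of the symmetric matrices $\partial^\mu P(y)$ with $|\mu|\le i$. Pass to a box on which $W_0,\dots,W_r$ have constant dimensions. They are proper subspaces, since they are orthogonal to $g(y)$ for $y\in G'$. Hence $W_i=W_{i+1}$ for some $i<r$. By Lemma \ref{lem:subspaces}(b), $W_i$ does not depend on $c$. Fix a line $(u,c_0)\in G'$ in this box; it meets $U'$. The points of $G\cap U'$ on nearby lines $(u,c)$ form a somewhere dense set, on which $f$ takes values in the proper subspace $W_i(u,c_0)$. This contradicts Lemma \ref{lem:real}(ii).

Choose $y_0\in G'$ and $\mu_0$ with $v=\partial^{\mu_0}P(y_0)g(y_0)\neq0$, such that $j=|\mu_0|$ is as small as possible. Then
\begin{equation}\label{eq:vanish}
\partial^\mu P(y)g(y)=0\qquad\text{for all }y\in G'\text{ and }|\mu|<j.
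\end{equation}
Apply the Leibniz rule to $P=P^2$ and use \eqref{eq:vanish}. This gives $v=P(y_0)v$, so $v\in W(y_0)$. By Lemma \ref{lem:regularity}(ii), we have $\ip{f(x_0)}v\neq0$ for some $x_0\in G\cap U'$ on $y_0$. By continuity, the polynomial
$$\pi(\tau)=\sum_{|\mu|=j}\frac{\tau^\mu}{\mu!}\ip{f(x)}{\partial^\mu P(y)g(y)}$$
is nonzero for all $(x,y)\in Z\cap(G\times G')$ close to $(x_0,y_0)$. These pairs are comeagre in a neighborhood of $(x_0,y_0)$ in $Z$, as the projections of $Z$ are open.

Fix such a pair. We check that $\pi$ is tangent to $R$ there. Taylor's formula at $y_\tau$ gives
$$P(y)=\sum_{|\mu|\le j}\frac{\tau^\mu}{\mu!}\partial^\mu P(y_\tau)+o(|\tau|^j).$$
For small $\tau\neq0$ with $(x,y_\tau)\in\Omega$, choose $y'_\tau\in G'$ within distance $|\tau|$ of $y_\tau$. Take it so close to $y_\tau$ that $R(x,y'_\tau)=R(x,y_\tau)$, and that the expansion remains valid with $y'_\tau$ in place of $y_\tau$. Since $f(x)\in W(y)$, equation \eqref{eq:vanish} and the continuity of $g$ on $G'$ yield
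$$\ip{f(x)}{g(y'_\tau)}=\ip{f(x)}{P(y)g(y'_\tau)}=\pi(\tau)+o(|\tau|^j).$$
Multiplying by $R(x,y_\tau)$ and using Lemma \ref{lem:real}(i) completes the proof.
\end{proof}

\subsection{Proof of the main theorems}\label{sect:final}

The following theorem says that, for the matrices $M_\phi$, arbitrary relations of bounded sign-rank are exactly as useful as products of the given inequalities.

\begin{theorem}\label{thm:general}
Let $\phi:\{\pm1\}^n\to\{\pm1\}$ and $\Gamma:\{\pm1\}^m\to\{\pm1\}$. The following are equivalent.
\begin{enumerate}
\item[\textup{(i)}] There is $r$ such that every finite submatrix of $M_\phi$ equals $\Gamma(M_1,\dots,M_m)$ for some matrices $M_i$ of sign-rank at most $r$.
\item[\textup{(ii)}] There are parities $\chi_1,\dots,\chi_m$ with $\phi=\Gamma(\chi_1,\dots,\chi_m)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A product $\pm\prod_{l\in I}t_l$ has rank at most $3^n$, so (ii) implies (i).

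Assume (i), and take the patterns $R_1,\dots,R_m$ on $\Omega$ given by Lemma \ref{lem:patterns}. The map $((x,y),\tau)\mapsto(x,y_\tau)$ is a homeomorphism from $Z\times\R^n$ to $X\times Y$. By the Kuratowski--Ulam theorem, the set $\{\tau:(x,y_\tau)\in\Omega\}$ is dense for generic $(x,y)\in Z$. By Lemma \ref{lem:tangent}, we can fix such a pair at which every $R_i$ has a tangent polynomial $\pi_i$.

Let $\lambda_l$ and $\chi_i$ be given by Lemma \ref{lem:separation} for these polynomials. Fix $\eps\in\{\pm1\}^n$ and put $v=(\eps_1\lambda_1,\dots,\eps_n\lambda_n)$. Choose $\tau_\nu$ with $(x,y_{\tau_\nu})\in\Omega$ and $\nu\tau_\nu\to v$. Then $\nu^{\deg\pi_i}\pi_i(\tau_\nu)\to\pi_i(v)\neq0$. By tangency, $R_i(x,y_{\tau_\nu})=\sgn\pi_i(v)=\chi_i(\eps)$ for large $\nu$. Also $\sgn\tau_\nu=\eps$ for large $\nu$. Therefore
$$\phi(\eps)=\Gamma(R_1(x,y_{\tau_\nu}),\dots,R_m(x,y_{\tau_\nu}))=\Gamma(\chi_1(\eps),\dots,\chi_m(\eps)),$$
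which is (ii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:hierarchy}]
Let $n=m+1$ and $\phi(\eps)=\min(\eps_1,\dots,\eps_n)$. Then $M_\phi$ is the incidence matrix of points and intersections of $m+1$ half-spaces in $\R^{m+2}$. It is also the intersection of $m+1$ matrices of sign-rank at most $3$. As $\phi$ is not a function of $m$ parities, condition (i) of Theorem \ref{thm:general} fails for every $\Gamma$.

Taking $m=1$ and $\Gamma$ to be the identity gives Theorem \ref{thm:main}. For Theorem \ref{thm:hierarchy}, let $r=\binom{d+D}{d}$. For each of the finitely many functions $\Gamma$, choose a finite submatrix of $M_\phi$ that violates (i) with this $r$. By \eqref{eq:linearize}, a finite submatrix containing all of them does not have description complexity $(d,D,m)$.
\end{proof}

Theorem \ref{thm:general} also covers adaptive queries, since $\Gamma$ may be a decision tree. Each nonempty leaf of a parity decision tree of depth $m$ on $m+1$ variables contains at least two inputs. Hence the intersection of $m+1$ half-spaces in $\R^{m+2}$ cannot be decided by $m$ adaptive queries to matrices of bounded sign-rank.

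\end{document}
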